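\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{mproposition}{Proposition}
\renewcommand{\themproposition}{\Alph{mproposition}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maintheoremprecise}{Main Theorem (precise form)}
\newtheorem*{auttheorem}{Theorem (automorphisms)}
\newtheorem*{gttheorem}{Theorem (Gorbovickis--Taflin)}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\D{\mathbb D}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\sx{\mathsf x}
\def\sy{\mathsf y}
\def\cc{\mathsf c}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\sep}{\medskip\begin{center}$\diamond$\end{center}\medskip}
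\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[Local density of wandering Fatou components]{Wandering Fatou components are locally dense in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $d\geq2$ and $k\geq2$, we prove that the endomorphisms of $\P^k(\C)$ of degree $d$ with a wandering Fatou component are dense in a non-empty open set of complex parameters. We obtain the same conclusion for polynomial automorphisms of $\C^2$, as conjectured by Berger and Biebler. The proof follows an infinite chain of tangencies using only eight parameters. In low degree the tangencies come from a blender located near a parabolic skew-product.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a holomorphic endomorphism of $\P^k=\P^k(\C)$, or a polynomial automorphism of $\C^2$. Its \emph{Fatou set} consists of the points near which the forward iterates form a normal family. A component of this set is \emph{wandering} if its successive images lie in pairwise distinct components.

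Rational maps of $\P^1$ have no wandering component, by Sullivan's theorem \cite{sul}. Astorg, Buff, Dujardin, Peters and Raissy \cite{abdpr} discovered that this fails on $\P^2$. Their examples are polynomial skew-products, and the mechanism is parabolic implosion. That method has since produced an automorphism of $\C^4$ \cite{hp}, examples based on Siegel disks \cite{abp}, and explicit quadratic skew-products \cite{abt}.

Berger and Biebler \cite{bb} found a second mechanism, which goes back to Colli and Vargas \cite{cv} and uses homoclinic tangencies. They obtained wandering components for a dense subset of an open set of \emph{real} H\'enon maps of degree $6$, and also for some real endomorphisms of $\P^2$. They conjectured that local density holds in the complex space $\mathrm{Aut}(\C^2)$ of polynomial automorphisms. The two-dimensional examples in all these works are skew-products or real maps, so they are confined to nowhere dense sets of complex parameters.

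\sep

Let $\cH_d(\P^k)$ be the space of endomorphisms of $\P^k$ of degree $d$, and let $\cP_d(\C^k)$ be the subspace of those induced by polynomial maps of $\C^k$.

\begin{maintheorem}
For all $d\geq2$ and $k\geq2$, there is a non-empty open subset of $\cH_d(\P^k)$ in which the maps with a wandering Fatou component are dense.
\end{maintheorem}

The open set lies near a degenerate quadratic map
\begin{equation}\label{eq:seed}
f_{c,\lambda,\epsilon}(z,w,v)=(z+z^2+c+\epsilon w,\ \lambda w+z,\ 0),
\end{equation}
where $v\in\C^{k-2}$ is absent if $k=2$. Here closeness is measured in the affine space of maps $(P_1,\dots,P_k)/Q$, where $P_i$ and $Q$ are polynomials of degree at most $d$ and $Q(0)=1$. Endomorphisms of degree $d$ are open and dense in this space, and $\cP_d(\C^k)$ is open and dense in the subspace $\{Q=1\}$.

\begin{maintheoremprecise}
Let $d,k\geq2$. Let $\cM$ be either $\cH_d(\P^k)$, or $\cP_d(\C^k)$ with $(d,k)\neq(2,2)$. For suitable $c,\lambda,\epsilon$, the map $f_{c,\lambda,\epsilon}$ has a neighborhood $\cU$ with the following property. In every non-empty open subset of $\cU\cap\cM$, the maps with a wandering Fatou component form a set of Hausdorff dimension at least $2\dim_\C\cM-16$.
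\end{maintheoremprecise}

The same method settles the conjecture of Berger and Biebler. For $b\neq0$ and a polynomial $P$, write $H_{P}(w,z)=(z,P(z)+bw)$.

\begin{auttheorem}
Let $0<|b|<1$. There exist polynomials $P,Q_1,\dots,Q_8$ with the following property. Set $S_\xi(w,z)=(w+\sum\xi_iQ_i(z),z)$. If $f\in\mathrm{Aut}(\C^2)$ is close enough to $H_P$ in the compact-open topology, then $f\circ S_\xi$ has a wandering Fatou component for some arbitrarily small $\xi\in\C^8$.

In particular, maps with a wandering component are dense in a non-empty open subset of $\mathrm{Aut}(\C^2)$, and in a non-empty open subset of the space of complex H\'enon maps of degree $d$, for every large $d$.
\end{auttheorem}

Two cases are not reached. We do not obtain local density in $\cP_2(\C^2)$, which has too few moduli for our argument, and the degree in the last theorem is not explicit. Proposition \ref{nodensity} below shows that local density cannot be upgraded to density in the bifurcation locus.

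\sep

Here is the idea of the proof. A small ball travels along a hyperbolic set of saddle type, passes through a quadratic tangency, returns to the hyperbolic set, and so on. Each tangency squares its size and each trip multiplies it by an expansion factor. The ball survives if all the tangencies are tuned accurately enough. Following Berger and Biebler, we tune them one at a time, reusing finitely many parameters cyclically. This requires a supply of fresh tangencies, at any precision $\eta$, for which the expansion is at most a fixed power of $1/\eta$. We call such tangencies \emph{robust}; the terms in the next statement are defined in \S\ref{sec:def}.

\begin{mproposition}\label{key}
Consider a holomorphic family of endomorphisms of $\P^k$, or of polynomial automorphisms, parameterized by an open set $\cN\subset\C^N$ and equipped with a system of branches. Suppose that $f_*\in\cN$ has eight robust tangencies of the same cost, whose unfolding functions have independent differentials at $f_*$. Then in every neighborhood of $f_*$, the parameters with a wandering Fatou component form a set of Hausdorff dimension at least $2N-16$.
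\end{mproposition}

The number eight matters, because quadratic endomorphisms of $\P^2$ have only nine moduli. We get robust tangencies from a blender, a device due to Bonatti and D\'iaz \cite{bd} and used on $\P^k$ by Dujardin \cite{du} and Taflin \cite{ta}. To stay within eight parameters, the blender must expand little compared with its contraction. We achieve this by letting orbits linger near the parabolic point of $z+z^2$, where the expansion is only polynomial in time.

\begin{mproposition}\label{robust}
For suitable $c,\lambda,\epsilon$, there is a system of branches over a neighborhood $\cU$ of $f_{c,\lambda,\epsilon}$ for which every map in $\cU$ has a robust tangency.
\end{mproposition}

\begin{mproposition}\label{independent}
For $\cM$ as in the Main Theorem, a dense subset of $\cU\cap\cM$ consists of maps with eight robust tangencies of the same cost, whose unfolding functions have independent differentials on $\cM$.
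\end{mproposition}

The Main Theorem is the combination of these three propositions. Proposition \ref{independent} rests on the independence of multipliers, proved by Gorbovickis and Taflin \cite{gt}. The principle that multipliers govern the unfolding of secondary tangencies is found in \cite{gst}, and a related argument for endomorphisms appears in \cite{gtv}.

Our last statement concerns the bifurcation locus in the sense of \cite{bbd}.

\begin{mproposition}\label{nodensity}
For every $d\geq2$, the bifurcation locus of $\cH_d(\P^2)$ contains a non-empty open set in which no map has a wandering Fatou component.
\end{mproposition}

\sep

Propositions \ref{key}, \ref{robust} and \ref{independent} are proved in Sections \ref{sec:wd}, \ref{sec:blender} and \ref{sec:indep}. Section \ref{sec:aut} treats automorphisms and depends only on Section \ref{sec:wd}. Section \ref{sec:none} contains the proof of Proposition \ref{nodensity}. Appendix \ref{app} collects the facts on graph transforms that are used throughout.

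\section{From tangencies to wandering domains}\label{sec:wd}

\subsection{Notation and definitions}\label{sec:def}

Let $X=\D^{k-1}$ and $Y=\D$. We identify $X\times Y$ with a subset of $\C^k$ by a chart defined near its closure. Let $\cC$ and $\cS$ be the open unit balls of $H^\infty(Y,\C^{k-1})$ and $H^\infty(X,\C)$. We think of $\gamma\in\cC$ as the curve $x=\gamma(y)$ and of $\phi\in\cS$ as the hypersurface $y=\phi(x)$. All norms are supremum norms, and $X',Y',\cC',\cS'$ denote the closed concentric balls of radius $9/10$.

We identify a parameter in $\cN$ with the corresponding map $f$. All objects below depend holomorphically on $f$, and all orbit segments stay in a fixed compact subset of $\C^k$.

A \emph{branch} $a$ is an integer $n_a\geq1$ together with a holomorphic map $(\sx_a,\sy_a):X\times Y\to X'\times Y'$ such that
\begin{equation}\label{eq:cross}
f^{n_a}\bigl(x,\sy_a(x,y)\bigr)=\bigl(\sx_a(x,y),y\bigr).
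\end{equation}
We treat branches as letters and read words in the order of time. By Appendix \ref{app}, a word $u=a_1\cdots a_n$ is again a branch, and $\sy_u(x,\cdot)$ is injective. Moreover, $u$ pushes curves forward and pulls hypersurfaces back, by holomorphic maps
\[\Gamma_u=\Gamma_{a_n}\circ\dots\circ\Gamma_{a_1}:\cC\to\cC',\qquad \Delta_u=\Delta_{a_1}\circ\dots\circ\Delta_{a_n}:\cS\to\cS'.\]
On constant functions, $\Gamma_u(x)=\sx_u(x,\cdot)$ and $\Delta_u(y)=\sy_u(\cdot,y)$.

\begin{definition}\label{def:system}
A \emph{system of branches} is a finite set of branches with constants $\kappa_a,\nu_a\leq1/2$ and $\Lambda_a\geq1$, extended multiplicatively to words, such that for all $f\in\cN$:
\begin{enumerate}
\item $\Gamma_a$ is $\kappa_a$-Lipschitz on $\cC'$ and $\Delta_a$ is $\nu_a$-Lipschitz on $\cS'$;
\item $|\partial_y\sy_u|\geq1/\Lambda_u$ for every word $u$;
\item there is a distinguished letter $p$ with $\kappa_p\leq\nu_p^{100}$ and $\Lambda_p\leq\nu_p^{-3/2}$, and the range of $\sy_p$ is at positive distance from the range of $\sy_a$ for every letter $a\neq p$.
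\end{enumerate}
\end{definition}

A left-infinite word $\omega^-$ (a \emph{past}) defines a curve $\gamma_{\omega^-}=\lim\Gamma_\beta(0)$, where $\beta$ runs over its terminal segments. Likewise a right-infinite word $\omega^+$ (a \emph{future}) defines a hypersurface $\phi_{\omega^+}$. We write $\phi_\infty$ for the hypersurface of $ppp\cdots$, which is the fixed point of $\Delta_p$.

A \emph{fold} consists of an iterate $G=(G^x,G^y)=f^{n_*}$, a disk $Y_*\subset Y'$ with $G(X\times Y_*)\subset X'\times Y'$, and an open set $\cS_*\subset\cS$. We require that for all $(\gamma,\phi,f)\in\cC\times\cS_*\times\cN$ the function
\begin{equation}\label{eq:Phi}
\Phi(y)=G^y(\gamma(y),y)-\phi\bigl(G^x(\gamma(y),y)\bigr)
\end{equation}
has exactly one critical point $\cc(\gamma,\phi)$ in $Y_*$, which is simple and stays in a fixed compact subset of $Y_*$. Let $\tau(\gamma,\phi)$ be the critical value. Both $\cc$ and $\tau$ are bounded holomorphic functions of $(\gamma,\phi,f)$. The first variation of $\tau$ is that of $\Phi(y)$ with $y$ frozen at the critical point.

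\begin{definition}\label{def:robust}
A \emph{tangency} of $f_*$ consists of a fold, a past $\omega^-$ and a future $\omega^+$, such that the \emph{unfolding function} $h(f)=\tau(\gamma_{\omega^-},\phi_{\omega^+})$ is defined near $f_*$ and vanishes at $f_*$.

Let $K^\pm\geq0$ satisfy $K^-+K^+\leq9/2$. The tangency is \emph{robust of cost $(K^-,K^+)$} if for every $L\geq1$ there are a neighborhood of $f_*$ and a constant $C$ as follows. For every $f$ in this neighborhood and every $\eta\in(0,1)$, there are words $\beta$ and $\alpha$ such that:
\begin{enumerate}
\item $\beta$ ends with the last $L$ letters of $\omega^-$ and does not contain $p$, and $\alpha$ begins with the first $L$ letters of $\omega^+$;
\item $|\tau(\Gamma_\beta\gamma,\Delta_\alpha\phi_\infty)|\leq C\eta$ at $f$, for all $\gamma\in\cC$;
\item $\Lambda_\beta\leq C\eta^{-K^-}$ and $\Lambda_\alpha\leq C\eta^{-K^+}$.
\end{enumerate}
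\end{definition}

\subsection{Proof of Proposition \ref{key}}

Denote by $G_j,\cc_j,\tau_j,h_j$ the objects attached to the eight tangencies, with $j$ read modulo $8$, and put $h=(h_1,\dots,h_8)$.

\step{1} \emph{Preparation.}
Choose an $8$-dimensional subspace $V\subset\C^N$ on which $Dh(f_*)$ is invertible, and use this isomorphism to identify $V$ with $\C^8$. By Cauchy's estimates there are arbitrarily small balls $\cN_2\Subset\cN_1$ centered at $f_*$, and $\eps_0>0$, such that every holomorphic map $\tilde h$ with $\|\tilde h-h\|\leq\eps_0$ on $\cN_1$ satisfies $\|D\tilde h|_V-\mathrm{id}\|\leq1/2$ on $\cN_2$. Such a map is $2$-Lipschitz along $V$. It vanishes at some point of $f+V$ within $2\|\tilde h(f)\|$ of $f$, provided the corresponding ball lies in $\cN_2$.

Take $\cN_1$ small, and then $L$ so large that the following holds on $\cN_1$. If $\beta,\alpha$ satisfy Definition \ref{def:robust}(1) for the $j$-th tangency and $(\gamma,\phi)\in\cC'\times\cS'$, then $(\Gamma_\beta\gamma,\Delta_\alpha\phi)$ lies in a fixed set on which $\cc_j$ and $\tau_j$ are uniformly Lipschitz, and
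\begin{equation}\label{eq:close}
|\tau_j(\Gamma_\beta\gamma,\Delta_\alpha\phi)-h_j|\leq\eps_0.
\end{equation}
Let $\cN_3\subset\cN_2$ be a ball around $f_*$ contained in the eight neighborhoods given by Definition \ref{def:robust} for this $L$. Fix any $f_0\in\cN_3$ with $h(f_0)=0$.

We will find a parameter in $(f_0+V)\cap\cN_3$ with a wandering component. This suffices. Indeed $\{h=0\}$ is a submanifold transverse to $V$, so the projection of the set of such parameters to $\C^N/V$ will have non-empty interior.

Set
\[\theta=7/4,\qquad\eta_n=\eta^{\theta^n},\qquad\text{and note that}\quad\theta^7-\tfrac12\theta^8>6,\quad\theta^8<100.\]
Here $\eta>0$ is small, and $C$ will denote constants independent of $\eta$ and of all indices. Let $N_n$ be the least integer with $\nu_p^{N_n}\leq\eta_n$.

\step{2} \emph{Selection of the parameter.}
We construct inductively words $\beta_n,\alpha_n$ and parameters $f_n\in f_0+V$. With $\alpha_0$ empty, put
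\[u_n=\alpha_{n-1}\,p^{N_n}\beta_n,\qquad\gamma_n=\Gamma_{u_n}(0).\]
Once the words up to stage $n$ are known, we define functions of $f\in\cN_1$ by descending recursion on $j$:
\[\phi^n_n=\Delta_{\alpha_n}\phi_\infty,\qquad\phi^n_{j-1}=\Delta_{u_j}\bigl(\cc_j(\gamma_j,\phi^n_j)\bigr),\qquad h^n_j=\tau_j(\gamma_j,\phi^n_j)\qquad(1\leq j\leq n).\]
For $j\leq0$ put $h_j^n=h_j$. The induction hypothesis is
\begin{equation}\label{eq:ind}
h^n_j(f_n)=0\quad\text{for }n-7\leq j\leq n.
\end{equation}
It holds for $n=0$.

Given $f_{n-1}$, let $\beta_n,\alpha_n$ be supplied by Definition \ref{def:robust} for the $n$-th tangency, the parameter $f_{n-1}$ and the precision $\eta_n$. Then $|h^n_n(f_{n-1})|\leq C\eta_n$. The hypersurfaces $\phi^n_{n-1}$ and $\phi^{n-1}_{n-1}$ both belong to $\Delta_{\alpha_{n-1}}\Delta_p^{N_n}(\cS')$, so they differ by at most $2\eta_n$. Each step of the descending recursion has Lipschitz constant at most $C\eta\leq1$. Hence on $\cN_1$,
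\begin{equation}\label{eq:update}
\|\phi^n_j-\phi^{n-1}_j\|\leq2\eta_n\quad\text{and}\quad|h^n_j-h^{n-1}_j|\leq C\eta_n\qquad(1\leq j<n).
\end{equation}
The eight functions $h^n_{n-7},\dots,h^n_n$ are therefore at most $C\eta_n$ at $f_{n-1}$. Ordered by residues modulo $8$, they form a map $\eps_0$-close to $h$, by \eqref{eq:close}. Step 1 gives $f_n$ satisfying \eqref{eq:ind} with $\|f_n-f_{n-1}\|\leq C\eta_n$. For small $\eta$, the sequence stays in $\cN_3$ and converges to some $f\in\cN_3$.

From now on everything is evaluated at this $f$. Let $\phi_j=\lim_n\phi_j^n$ and $c_j=\cc_j(\gamma_j,\phi_j)$, so that $\phi_{j-1}=\Delta_{u_j}(c_j)$. The $j$-th equation was solved exactly at stage $j+7$, and stage $n$ changed its value by at most $C\eta_n$. Together with Definitions \ref{def:system}(3) and \ref{def:robust}(3), this gives
\begin{equation}\label{eq:three}
|\tau_j(\gamma_j,\phi_j)|\leq C\eta_{j+8},\qquad\kappa_{u_j}\leq\eta_j^{100}\leq\eta_{j+8},\qquad\Lambda_{u_j}\leq C\eta_j^{-6}.
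\end{equation}

\step{3} \emph{An open set follows the chain.}
Put $r_j=\eta_{j+8}^{1/2}$ and
\[T_j=\bigl\{(\sx_{u_j}(x,y),y)\ ;\ x\in X',\ |y-c_j|<r_j\bigr\}.\]
A point of $T_j$ is within $\kappa_{u_j}$ of $(\gamma_j(y),y)$, and $c_j$ is the critical point of the function \eqref{eq:Phi}. So by \eqref{eq:three} its image $(x',y')$ under $G_j$ satisfies
\[|y'-\sy_{u_{j+1}}(x',c_{j+1})|=|y'-\phi_j(x')|\leq C(\eta_{j+8}+r_j^2+\kappa_{u_j})\leq C\eta_{j+1}^{\theta^7}.\]
By Koebe's quarter theorem, the image of $D(c_{j+1},r_{j+1})$ under $\sy_{u_{j+1}}(x',\cdot)$ contains the disk centered at $\phi_j(x')$ of radius
\[\frac{r_{j+1}}{4\Lambda_{u_{j+1}}}\geq C^{-1}\eta_{j+1}^{6+\theta^8/2}.\]
Since $\theta^7>6+\theta^8/2$, this disk contains $y'$ when $\eta$ is small. By \eqref{eq:cross}, the iterate attached to $u_{j+1}$ sends $(x',y')$ into $T_{j+1}$.

Consequently the connected open set
\[U=\bigl\{(x,\sy_{u_1}(x,y))\ ;\ \|x\|<9/10,\ |y-c_1|<r_1\bigr\}\]
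follows $u_1,G_1,u_2,G_2,\dots$ forever. Its orbit is bounded, so $U$ lies in a Fatou component $\Omega$.

\step{4} \emph{The component wanders.}
Suppose that $f^l(\Omega)$ and $f^{l+q}(\Omega)$ lie in the same component $\Omega'$, with $q\geq1$. Let $t_j$ be the time at which $U$ completes the block $p^{N_j}$ of $u_j$, and let $t_j'=t_j-qn_p$.

The position at time $t_j'$ is a bounded holomorphic function of two data: the $x$-coordinate at the start of $u_j$, and the $y$-coordinate at its end. These range over subsets of $X'$ and $Y'$ whose diameters tend to $0$, because $\operatorname{diam}T_j\to0$. Thus $\operatorname{diam}f^{t_j'}(U)\to0$. As $f^l(U)$ is open, every limit of $(f^{t_j'-l})$ on $\Omega'$ is constant.

For $\xi\in U$, both $f^l(\xi)$ and $f^{l+qn_p}(\xi)$ belong to $\Omega'$. So the distance between $f^{t_j'}(\xi)$ and $f^{t_j}(\xi)$ tends to $0$. But for large $j$ the first point is about to follow $p$, while the second is about to follow a letter of $\beta_j$. This contradicts Definition \ref{def:system}(3).\qed

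\section{A blender near a parabolic skew-product}\label{sec:blender}

In this section we prove Proposition \ref{robust}. Parameters range over the affine space of maps $(P_1,\dots,P_k)/Q$ described in the introduction. We put $R_c(z)=z+z^2+c$. For $\gamma\in\cC$, let $\ell(\gamma)=\gamma^1(0)$ be the first coordinate of $\gamma(0)$, and let $e$ be the constant function $(1,0,\dots,0)$.

\subsection{The branches}

\begin{lemma}\label{lem:branches}
There exist $\lambda\in\D\setminus\{0\}$, $\rho\in(0,10^{-4})$, a chart, and a system of branches over a ball $\cN_0$ centered at $f_{0,\lambda,0}$, with the following properties. The letters are integers $a\geq5$ with $n_a=a$. Those other than $p$ form the set $\cA=\{a\,;\,\rho/3\leq|\lambda|^a\leq3\rho\}$.
\begin{enumerate}
\item For $a\in\cA$ we have $\Lambda_a\leq(6\rho)^{-9/2}$, and for all $\gamma\in\cC$,
\[\bigl\|\lambda^{-a}\Gamma_a(\gamma)-(1+\ell(\gamma))e\bigr\|\leq\rho^2.\]
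\item If $\rho/2<|t|<2\rho$, there is $a\in\cA$ with $|t\lambda^{-a}-1-\rho|\leq6\rho/100$.
\item The set $\cA^*=\{a\,;\,0.9\rho\leq|\lambda|^a\leq1.1\rho\}$ has at least nine elements.
\item The fixed point of $(\sx_a,\sy_a)$ is a saddle of exact period $a$, whose two largest eigenvalues are simple. The unstable eigenvalue $\sigma$ for $a=p$ satisfies $\nu_p^2|\sigma|<1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Dynamics in the base.} The inverse branch $g(z)=-1/2+\sqrt{z+1/4}$ of $R_0$ preserves the upper half-plane. Near $0$ we have $g(z)=z-z^2+O(z^3)$, and the attracting petal of $g$ meets the upper half-plane. By Vitali's theorem and the usual parabolic asymptotics, locally uniformly on this half-plane,
\[g^n(z)=\frac1n+O\Bigl(\frac{\log n}{n^2}\Bigr),\qquad|(g^n)'(z)|=\prod_{j=1}^n|1+2g^j(z)|^{-1}\asymp n^{-2}.\]
The point $\zeta=e^{2\pi i/3}$ satisfies $R_0(\zeta)=-1$ and $R_0(-1)=0$, and $R_0^2$ is univalent near it. We use the coordinate $y=10(z-\zeta)$. For large $n$, let $g_n$ be $g^{n-2}$ followed by the inverse branch of $R_0^2$ sending $0$ to $\zeta$. In the coordinate $y$, near $\overline Y$, we have $|g_n|\asymp1/n$ and $|g_n'|\asymp n^{-2}$.

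\emph{Dynamics in the fiber.} Set
\[\Theta_\lambda(z)=\sum_{j\geq1}\lambda^{j-1}g^j(z),\qquad B(\lambda)=\Theta_\lambda(\zeta)+\zeta\lambda^{-1}-\lambda^{-2}.\]
Since $|g^j-g^{j+1}|=|g^{j+1}|^2$, Abel summation bounds the tail $\sum_{j\geq n}$ by $O(|\lambda|^{n-1}/n)$. This is uniform for $z$ near $\overline Y$ and $\lambda\in\overline\D$ away from $1$. Thus $B$ extends continuously to the unit circle minus $\{1\}$. It has a pole at $0$, so it cannot vanish on an arc. Fix $\lambda_0\neq1$ on the unit circle with $B(\lambda_0)\neq0$. The next estimates are uniform for $\lambda\in\D$ close to $\lambda_0$.

Consider an orbit $(z_j,w_j)_{-n\leq j\leq0}$ of $f_{0,\lambda,0}$ lying over the branch $g_n$. Then $z_{-j}=g^j(z_0)$ for $j\leq n-2$, while $z_{1-n}=-1+O(1/n)$ and $z_{-n}=\zeta+O(1/n)$. From $w_0=\lambda^nw_{-n}+\sum_{j=1}^n\lambda^{j-1}z_{-j}$ we get
\[w_0-\Theta_\lambda(z_0)=\lambda^n\bigl(w_{-n}-\Theta_\lambda(z_{-n})+B(\lambda)+O(1/n)\bigr),\]
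where the error depends only on $z_0$. So in the chart $x=\bigl((w-\Theta_\lambda(z))/B(\lambda),v\bigr)$ we have a branch
\[\sx_n(x,y)=\lambda^n\bigl(x^1+1+O(1/n),\,0\bigr),\qquad\sy_n(x,y)=g_n(y).\]
Since $g_n=O(1/n)$, Schwarz's lemma yields
\begin{equation}\label{eq:Gn}
\Gamma_n(\gamma)=\lambda^n\bigl((1+\ell(\gamma))e+O(1/n)\bigr).
\end{equation}

\emph{Choice of the constants.} Let $m$ be a large prime, and take
\[\lambda=\exp(-m^{-2}+2\pi ij/m),\qquad\rho=100/m,\]
where $j\not\equiv0\pmod m$ is such that $\lambda$ is close to $\lambda_0$. The chart is now fixed. The elements of $\cA$ are of order $m^2\log m$. So $1/a=o(\rho^2)$ and $a^2=o(\rho^{-9/2})$, and (3) holds.

The arguments of the powers $\lambda^a$ take all values in $2\pi\Z/m$. For a fixed argument, the moduli form a geometric progression of ratio $e^{-1/m}$. Hence for $t$ as in (2), some $a$ satisfies $|\log(t\lambda^{-a}/(1+\rho))|\leq(\pi+1)/m$. This $a$ lies in $\cA$, and (2) follows.

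Finally take $p$ much larger than $\max\cA$, and apply Lemma \ref{lem:pert}. We get $\nu_p\asymp p^{-2}$, $\Lambda_p\asymp p^2$ and $\kappa_p=2|\lambda|^p$. The range of $g_p$ is much closer to $0$ than the ranges of the other $g_a$. So for small $\cN_0$ we have a system of branches, and (1) follows from \eqref{eq:Gn}.

For $f_{0,\lambda,0}$, the eigenvalues of the periodic point of $a$ are $\lambda^a$, a number of modulus $\asymp a^2$, and $k-2$ zeros. Exactly one of its first $a$ iterates satisfies $\Re z<-3/4$, so its period is $a$. These properties give (4) on a small ball $\cN_0$.
\end{proof}

\subsection{The covering property}

Let $\delta=10^{-4}$. A holomorphic function $\psi$ on $\cC$ is \emph{flat} if
\[\psi=s\,(\ell-t+E),\qquad s\neq0,\quad E(0)=DE(0)e=0,\quad\sup|E|<\delta.\]
The \emph{slope} $s=D\psi(0)e$ and the \emph{root} $t=-\psi(0)/s$ are determined by $\psi$. We call $\psi$ \emph{centered} if it is flat and $\rho/2<|t|<2\rho$. Both conditions are open for the uniform norm.

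We will use the following consequence of Cauchy's estimate. If $\psi=s_0(\ell-t_0+E_0)$ with $\sup|E_0|\leq\eps\leq\delta/5$, then $\psi$ is flat, and
\begin{equation}\label{eq:norm}
|s/s_0-1|\leq\eps,\qquad|t-t_0|\leq2\eps(1+|t_0|),\qquad\sup|E|\leq4\eps.
\end{equation}

\begin{lemma}\label{lem:cover}
Let $f\in\cN_0$ and let $\psi$ be flat, with slope $s$ and root $t$.
\begin{enumerate}
\item For every $a\in\cA$, the function $\psi\circ\Gamma_a$ is flat. Its slope has modulus at most $6\rho|s|$, and its error term is at most $\rho/25$.
\item If $\psi$ is centered, so is $\psi\circ\Gamma_a$ for some $a\in\cA$.
\item If $\psi(\gamma_\omega)=0$ for a past $\omega$ with letters in $\cA$ and last letter in $\cA^*$, then $3\rho/4<|t|<5\rho/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Schwarz's lemma, $|E(\gamma)-DE(0)\gamma|\leq2\delta\|\gamma\|^2$. Lemma \ref{lem:branches}(1) gives $\|\Gamma_a\gamma\|\leq3|\lambda|^a\leq9\rho$. Since $DE(0)e=0$, we obtain
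\[\psi\circ\Gamma_a=s\lambda^a\bigl(\ell-(t\lambda^{-a}-1)+E_0\bigr),\qquad|E_0|\leq\rho^2+\delta\rho^2+54\delta\rho\leq\rho/100.\]
Now (1) follows from \eqref{eq:norm}. If $a$ is given by Lemma \ref{lem:branches}(2), the new root is within $\rho/10$ of $\rho$, which proves (2).

In (3), let $a$ be the last letter. Then $\gamma_\omega=\Gamma_a(\gamma)$ with $\|\gamma\|\leq9\rho$, so $\|\lambda^{-a}\gamma_\omega-e\|\leq10\rho$. It remains to note that $t=\ell(\gamma_\omega)+E(\gamma_\omega)$ and $|E(\gamma_\omega)|\leq\delta\|\gamma_\omega\|$.
\end{proof}

\begin{lemma}\label{lem:robust}
Fix a fold and a future $\omega^+$ ending with $ppp\cdots$, and write $\psi_\beta=\tau(\Gamma_\beta(\cdot),\phi_{\omega^+})$. Suppose that $\omega^-$ has letters in $\cA$, and that at $f_*$ the function $\psi_\beta$ is centered for all long terminal segments $\beta$ of $\omega^-$. Then these data form a robust tangency of $f_*$, of cost $(9/2,0)$.

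Any word $\beta$ with letters in $\cA$ for which $\psi_\beta$ is centered at $f_*$ extends to such a past.
\end{lemma}

\begin{proof}
The last assertion is Lemma \ref{lem:cover}(2). A centered function is bounded by twice the modulus of its slope, and the slopes tend to $0$. So $h(f_*)=0$.

Given $L$, take a terminal segment $\beta_0$ of length at least $L$ with $\psi_{\beta_0}$ centered at $f_*$. It stays centered for nearby $f$. For such $f$, use Lemma \ref{lem:cover}(2) to prepend $l$ letters, where $l$ is the least integer with $(6\rho)^l\leq\eta$. The resulting word $\beta$ satisfies $|\psi_\beta|\leq C\eta$ and $\Lambda_\beta\leq C(6\rho)^{-9l/2}\leq C'\eta^{-9/2}$. For $\alpha$, take a fixed long initial segment of $\omega^+$.
\end{proof}

\subsection{The fold}\label{sec:fold}

When $\epsilon=0$, the hypersurface $\phi_\infty$ is $\{z=z_p(c)\}$, where $z_p(c)$ is a repelling periodic point of $R_c$. The parabolic parameter $c=0$ lies in the bifurcation locus of the family $(R_c)$. By Montel's theorem, there is $c_0$ arbitrarily close to $0$ such that the critical point $-1/2$ of $R=R_{c_0}$ lands on $z_p(c_0)$. This relation is not persistent, since at $c=0$ the critical orbit tends to $0$.

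The derivatives $D_l=(R^l)'(R(-1/2))$ are non-zero and grow exponentially. The series $\sum_{l\geq0}\lambda_1^l/D_l$ is thus holomorphic in $\lambda_1\in\D$, with value $1$ at $0$. Choose $\lambda_1$ close to $\lambda$ for which it does not vanish. We may assume that $f_{c_0,\lambda_1,0}\in\cN_0$.

Preimages of $-1/2$ accumulate on $z_p(c_0)$. Pick one, say $z_*$, with $R^j(z_*)=-1/2$ and with coordinate $|y_*|<1/2$. Take $n_*>j$ with $R^{n_*}(z_*)=z_p(c_0)$. Since $-1/2$ is not periodic, $z_*$ is a simple critical point of $R^{n_*}$. The fiber over $z_p(c_0)$ is contracted to the saddle. So after adding a multiple of $p$ to $n_*$, the map $G=f_{c_0,\lambda_1,0}^{n_*}$ sends $\overline X\times\{y_*\}$ into the interior of $X'\times Y'$.

Choose a small disk $Y_*$ around $y_*$, a small ball $\cS_*$ around $\phi_\infty$, and a small ball $\cN\subset\cN_0$ around $f_{c_0,\lambda_1,0}$ on which $\phi_\infty$ stays in $\cS_*$. Then \eqref{eq:Phi} is uniformly close to $10(R^{n_*}(z)-z_p(c_0))$. By Rouch\'e's theorem we have a fold over $\cN$. For the maps $f_{c,\lambda_1,0}$,
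\begin{equation}\label{eq:nonpers}
\tau(\gamma,\phi_\infty)=10\bigl(R_c^{n_*-j}(-1/2)-z_p(c)\bigr).
\end{equation}
This does not depend on $\gamma$, and it has an isolated zero at $c_0$.

\begin{lemma}\label{lem:speed}
At $f_{c_0,\lambda_1,0}$ we have $\partial_\epsilon\tau(\gamma,\phi_\infty)=T\gamma^1(y_*)+T'$, where $T,T'$ are constants and $T\neq0$.
\end{lemma}

\begin{proof}
Let $(z_i,w_i,v_i)$ be the orbit of $(\gamma(y_*),y_*)$, and let a dot denote $\partial_\epsilon$ at $\epsilon=0$. Then $\dot z_{i+1}=R'(z_i)\dot z_i+w_i$. As $R'(z_j)=0$, we get
\[\dot z_{j+1+i}=D_i\sum_{l=0}^iw_{j+l}/D_l.\]
Now consider the point of the hypersurface $\phi_\infty$ with the same $x$-coordinate as $G(\gamma(y_*),y_*)$. The two points coincide when $\epsilon=0$. The orbit of the new point is bounded uniformly in $\epsilon$. So the variation of its $z$-coordinates is the bounded solution of the same recurrence, namely $-D_i\sum_{l>i}w_{j+l}/D_l$. Subtracting at time $n_*$,
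\[\partial_\epsilon\tau=10D_{n_*-j-1}\sum_{l\geq0}w_{j+l}/D_l.\]
Finally $w_i=\lambda_1^iB(\lambda)\gamma^1(y_*)$ up to terms independent of $\gamma$. So $T\neq0$ by the choice of $\lambda_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{robust}]
Fix $a_0\in\cA^*$, and let $\gamma_0$ be the fixed point of $\Gamma_{a_0}$. By \eqref{eq:nonpers} and Hurwitz's theorem, for small $\epsilon$ there is $c(\epsilon)$, tending to $c_0$, such that $\tau(\gamma_0,\phi_\infty)=0$ at $f_{c(\epsilon),\lambda_1,\epsilon}$.

The bounded holomorphic function $\tau(\gamma,\phi_\infty)-\tau(0,\phi_\infty)$ of $(\gamma,c,\epsilon)$ vanishes when $\epsilon=0$. By Lemma \ref{lem:speed}, it equals $\epsilon T(\gamma^1(y_*)+o(1))$ as $(c,\epsilon)\to(c_0,0)$, uniformly on $\cC$. By Lemma \ref{lem:branches}(1), for some $t_0$,
\[\tau(\Gamma_{a_0}(\cdot),\phi_\infty)=\epsilon T\lambda^{a_0}(\ell-t_0+E_0),\qquad|E_0|\leq\rho^2+o(1).\]
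For small $\epsilon\neq0$, this function is flat at $f_{c(\epsilon),\lambda_1,\epsilon}$. It vanishes at $\gamma_0$, so it is centered by Lemma \ref{lem:cover}(3).

Let $\cU\subset\cN$ be the open set of maps for which this function is centered. It contains $f_{c(\epsilon),\lambda_1,\epsilon}$, and Lemma \ref{lem:robust} applies to each of its elements.
\end{proof}

\section{Independent tangencies}\label{sec:indep}

This section proves Proposition \ref{independent}. We compare one tangency with nearby ones at eight different scales, and show that the differences of their unfolding functions detect multipliers.

\subsection{Multipliers}

An \emph{eigenvalue function} is the analytic continuation of a simple eigenvalue of a cycle, none of whose eigenvalues equals $1$. We use the two main independence theorems of \cite{gt}, in the following form.

\begin{gttheorem}
Let $M=\binom{d+k}{k}-k-1$. Any $(k+1)M$ eigenvalue functions on $\cH_d(\P^k)$, attached to distinct cycles of periods at least $5$, are algebraically independent. The same holds for any $kM$ such functions on $\cP_d(\C^k)$.
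\end{gttheorem}

These numbers are at least $9$ for the spaces $\cM$ of the Main Theorem. Hence any nine such functions have independent differentials on a dense open subset of their domain.

\begin{lemma}\label{lem:mu}
For $a\in\cA$, let $\mu_a$ be the stable eigenvalue of largest modulus of the saddle of $a$. If $\psi$ is flat with slope $s$, then for every $L\geq1$ the slope of $\psi\circ\Gamma_a^L$ has modulus between $\frac14|s\mu_a^L|$ and $4|s\mu_a^L|$.
\end{lemma}

\begin{proof}
Let $\gamma_a$ be the fixed point of $\Gamma_a$. By Lemma \ref{lem:branches}(1) and Cauchy's estimate, $\lambda^{-a}D\Gamma_a(\gamma_a)$ is within $2\rho^2$ of the rank one projection $\gamma\mapsto\ell(\gamma)e$. So $D\Gamma_a(\gamma_a)$ has an eigenvector $e_a=e+O(\rho^2)$, with eigenvalue $\mu=\lambda^a(1+O(\rho^2))$.

Let $y_a$ be the $y$-coordinate of the saddle. Near the saddle, $f^a$ maps the curve $\gamma$ into the curve $\Gamma_a\gamma$. Differentiating in $\gamma$, we see that $Df^a$ multiplies the non-zero vector $(e_a(y_a),0)$ by $\mu$, modulo the invariant line tangent to $\gamma_a$. Thus $\mu$ is an eigenvalue of the saddle. As $\cN_0$ is small, $\mu=\mu_a$.

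For any flat function, the derivative at $\gamma_a$ along $e_a$ has modulus within a factor $2$ of that of the slope. We conclude with the identity $D(\psi\circ\Gamma_a^L)(\gamma_a)e_a=\mu_a^LD\psi(\gamma_a)e_a$.
\end{proof}

Let $\phi_N=\Delta_p^N\Delta_{a_0}\phi_\infty$ be the hypersurface of the future $p^Na_0ppp\cdots$.

\begin{lemma}\label{lem:sigma}
For large $N$, uniformly for $\gamma\in\cC'$ and $f$ in a compact subset of $\cN$,
\[|\tau(\gamma,\phi_N)-\tau(\gamma,\phi_\infty)|\asymp|\sigma|^{-N}.\]
\end{lemma}

\begin{proof}
Put $F(x,y)=y-\phi_\infty(x)$. The functions $F(\sx_p(x,y),y)$ and $F(x,\sy_p(x,y))$ have the same zeros, because $\Delta_p\phi_\infty=\phi_\infty$ and $\sy_p(x,\cdot)$ is injective. These zeros are simple in $y$. So the quotient $J$ of the first function by the second is holomorphic and does not vanish. At the saddle, $J=\sigma$.

For $x\in X'$, follow the point $(x_0,y_0)=(x,\phi_N(x))$ along $p^N$. Its $i$-th position $(x_i,y_i)$ is the intersection of $\Gamma_p^i(x)$ with $\phi_{N-i}$. It therefore lies within $O(2^{-i}+2^{i-N})$ of the saddle. Hence
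\[\frac{|F(x_N,y_N)|}{|F(x_0,y_0)|}=\prod_{i<N}|J(x_i,y_{i+1})|\asymp|\sigma|^N.\]
By Definition \ref{def:system}(3), $|F(x_N,y_N)|\asymp1$. Thus $|\phi_N-\phi_\infty|\asymp|\sigma|^{-N}$ on $X'$.

By \eqref{eq:Phi}, the derivative of $\tau$ with respect to $\phi$ is minus the evaluation at a point of $X'$. The second order term is $O(\nu_p^{2N})$, which is $o(|\sigma|^{-N})$ by Lemma \ref{lem:branches}(4).
\end{proof}

\subsection{Proof of Proposition \ref{independent}}

Choose distinct letters $a_1,\dots,a_8\in\cA^*$ and write $\mu_i=\mu_{a_i}$. Every non-empty open subset of $\cU\cap\cM$ contains a closed ball on which
\begin{equation}\label{eq:indep}
d\log\mu_1,\ \dots,\ d\log\mu_8,\ d\log\sigma
\end{equation}
are independent at each point. Let $W$ be its interior, and let $W_0$ be the concentric ball of half the radius. We will find the required map in $W_0$.

Write $\psi_\beta=\tau(\Gamma_\beta(\cdot),\phi_\infty)$. If $\beta$ has letters in $\cA$ and ends with $a_0$, then $\psi_\beta$ is flat throughout $\cU$, by Lemma \ref{lem:cover}(1).

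\step{1} \emph{Prescribing the remote past.}
The center of $W$ has a tangency with future $ppp\cdots$ and with a past $\omega$ ending with $a_0$. Its unfolding function is holomorphic on the ball $\cN$. By \eqref{eq:nonpers} it does not vanish identically, even on the subspace $\{Q=1\}$. By Rouch\'e's theorem on a suitable complex line, every holomorphic function uniformly close to it on $W$ has a zero in $W_0$.

So $\omega$ has a terminal segment $\beta_0$ with this property: for any past $\omega'$ ending with $\beta_0$, the function $\tau(\gamma_{\omega'},\phi_\infty)$ vanishes somewhere in $W_0$.

\step{2} \emph{A first tangency.}
Let $L$ be a large integer. Implied constants below do not depend on $L$. Set
\[\beta_i=a_i^L\beta_{i-1}\quad(1\leq i\leq8),\qquad\omega_0=\cdots a_0a_0\beta_8,\qquad h_0=\tau(\gamma_{\omega_0},\phi_\infty).\]
Let $f_L\in W_0$ be a zero of $h_0$. All letters preceding $\beta_0$ lie in $\cA^*$. So by Lemma \ref{lem:cover}(3), for every terminal segment $\beta$ of $\omega_0$ containing $\beta_0$, the root of $\psi_\beta$ at $f_L$ has modulus in $(3\rho/4,5\rho/4)$. By Lemma \ref{lem:robust}, this tangency is robust.

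Let $s_i$ be the slope of $\psi_{\beta_i}$, a non-vanishing holomorphic function on $W$. Lemma \ref{lem:mu} gives $|s_i|\asymp|\mu_1\cdots\mu_i|^L$ on $W$. By Cauchy's estimates,
\begin{equation}\label{eq:ds}
d\log s_i=L\sum_{j\leq i}d\log\mu_j+O(1)\quad\text{on }W_0.
\end{equation}

\step{3} \emph{Eight more tangencies.}
For $1\leq i\leq8$, Lemma \ref{lem:sigma} provides an integer $N_i$ such that, at $f_L$,
\[|\sigma|^{-N_i}\asymp|s_i|\qquad\text{and}\qquad\sup_\cC\bigl|\tau(\Gamma_{\beta_i}(\cdot),\phi_{N_i})-\psi_{\beta_i}\bigr|\leq\rho|s_i|/100.\]
The error term of $\psi_{\beta_i}$ is at most $\rho/25$. So \eqref{eq:norm}, with $\eps=\rho/20$, shows that $\tau(\Gamma_{\beta_i}(\cdot),\phi_{N_i})$ is centered at $f_L$. By Lemma \ref{lem:robust}, $f_L$ has a robust tangency whose past $\omega_i$ ends with $\beta_i$, with unfolding function $h_i=\tau(\gamma_{\omega_i},\phi_{N_i})$.

\step{4} \emph{Independence.}
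On $W$, write $h_i-h_0=A_i+A_i'$, where
\begin{align*}
A_i&=\tau(\gamma_{\omega_i},\phi_\infty)-\tau(\gamma_{\omega_0},\phi_\infty)=s_i\chi_i,\\
A_i'&=\tau(\gamma_{\omega_i},\phi_{N_i})-\tau(\gamma_{\omega_i},\phi_\infty)=\sigma^{-N_i}\chi_i'.
\end{align*}
Since $A_i$ is a difference of two values of the flat function $\psi_{\beta_i}$, we have $|\chi_i|\leq3$ on $W$. By Lemma \ref{lem:sigma}, $|\chi_i'|\asymp1$ on $W$. At $f_L$ we have $A_i=-A_i'\neq0$, so $|\chi_i(f_L)|\asymp1$. Therefore $d\log\chi_i$ and $d\log\chi_i'$ are $O(1)$ at $f_L$. With \eqref{eq:ds} we obtain, at $f_L$,
\[\frac{dh_i-dh_0}{A_i}=d\log A_i-d\log A_i'=L\sum_{j\leq i}d\log\mu_j+N_i\,d\log\sigma+O(1).\]
Divide by $L$ and reduce modulo $d\log\sigma$. By the independence of \eqref{eq:indep}, these eight covectors are independent when $L$ is large. So eight of the differentials $dh_0,\dots,dh_8$ are independent at $f_L$. All nine tangencies have cost $(9/2,0)$. This proves Proposition \ref{independent}, and with it the Main Theorem.\qed

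\section{Polynomial automorphisms}\label{sec:aut}

For a plane automorphism, the images of distinct branches cannot overlap as they did in Section \ref{sec:blender}. Robust tangencies must then come from choosing the past and the future together. As Buzzard did in \cite{bu}, we build a piecewise model and apply Runge's theorem. The covering argument is a simple instance of the recurrent compact set criterion of Moreira and Yoccoz \cite{my}.

Fix $b$ with $0<|b|<1$. We use the chart $x=w-3$, $y=z$.

\subsection{The model}

\begin{lemma}\label{lem:real}
Let $(F_a)$ be a finite family of maps. Suppose each $F_a$ is a polynomial shear $(w,z)\mapsto(w+q(z),z)$ followed by an affine map of Jacobian $(-b)^{n_a}$, with $n_a\geq4$. Let $D$ be a closed disk, and let the closed disks $D_a,D_a'$ be pairwise disjoint and satisfy $F_a(D\times D_a)\subset D_a'\times\C$.

Then there is a function $P_0$, holomorphic near a finite union of disjoint closed disks that includes the $D_a$, such that $H_{P_0}^{n_a}=F_a$ on $D\times D_a$. At times $1,\dots,n_a-1$, the $z$-coordinate of these orbits avoids all the disks $D_{a'}$.
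\end{lemma}

\begin{proof}
The map $H_Q$ is the horizontal shear by $Q/b$ followed by $H_0$. Conjugation by $H_0$ exchanges horizontal and vertical shears. So the compositions of $n$ maps $H_Q$ are exactly the products of $n$ alternating shears, the first one horizontal, followed by $H_0^n$. Every affine map of Jacobian $1$ is a product of four such shears.

Hence, with $n=n_a$, we can write $F_a(z_{-1},z_0)=(z_{n-1},z_n)$, where $z_{i+1}=q_i(z_i)+bz_{i-1}$ for some polynomials $q_i$. On $D\times D_a$ we have $z_0\in D_a$ and $z_{n-1}\in D_a'$. Translating $z_1,\dots,z_{n-2}$ by constants only changes the $q_i$. We can thus make these variables range over closed disks disjoint from one another and from all the other disks. Define $P_0=q_i$ on the disk containing $z_i$.
\end{proof}

Choose small constants $\eps$, then $\delta$, then $\nu$. Below, $O(\eps)$ and $O(\delta)$ involve absolute constants, while $O(\nu)$ may depend on $b$. Take $n\geq4$ with $|b|^n\leq\nu^{200}$. The model has three kinds of pieces.

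\emph{Past letters} $a$ have $n_a=4$ and
\[\sx_a=x_a+\lambda_ax,\qquad\sy_a=y_a+b^{-4}\lambda_ay,\qquad\lambda_a=\nu e^{\eps\iota},\quad\iota\in\{\pm1\pm i\}.\]
There is one for each $\iota$ and each class of $\frac\nu4\Z[i]$ modulo $3\nu\Z[i]$, and $x_a/2$ belongs to this class. We choose the $x_a$ at mutual distance at least $3\nu$, with $|x_a|/\nu$ bounded by an absolute constant.

\emph{Future letters} $a'$ have $n_{a'}=n$ and
\[\sx_{a'}=x_{a'}+(-b)^n\nu x,\qquad\sy_{a'}=y_{a'}+\nu y,\]
where $y_{a'}$ runs over $3\nu\Z[i]\cap D(0,0.7)$. One of them is chosen as $p$.

\emph{Eight folds} of length $n$ are given, for $y\in D(y_i,\nu)$, by
\[G_i(x,y)=\Bigl(x_i-2(-b)^n(y-y_i),\ \frac x2+\frac{(y-y_i)^2}{4\nu^2}\Bigr).\]

The points $y_a,x_{a'},x_i,y_i$ are taken within $O(\nu)$ of $3/4$. They can be spaced so that Lemma \ref{lem:real} applies to neighborhoods of the closures of all the pieces. Let $P_0$ be the resulting function. Let $Q_i^0$ equal $1$ on the disk of the $i$-th fold and $0$ on the other disks.

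Define $S_\xi^0$ from the $Q_i^0$ as in the introduction. For $\|\xi\|<\nu/100$, the map $H_{P_0}\circ S^0_\xi$ has the same branches as $H_{P_0}$, and its folds are $G_i(x+\xi_i,y)$. By Runge's theorem, choose polynomials $P$ and $Q_i$ very close to $P_0$ and $Q_i^0$. If $f$ is close to $H_P$ on a large compact set, the family $f\circ S_\xi$ is then as close as we wish to the model family, near all the relevant orbit segments.

By Lemma \ref{lem:pert}, this family carries a system of branches, with $\Lambda_a,\Lambda_{a'}\leq(2\nu)^{-2}$. Put $\ell(\gamma)=\gamma(3/4)/2$ and $\ell'(\phi)=\phi(3/4)$. In the model, $\Phi'(y)=(y-y_i)/(2\nu^2)+O(1)$, so each $G_i$ is a fold with $\cS_*=\cS$ and critical point $y_i+O(\nu^2)$. For the model, hence for the perturbed family, we have on $\cC\times\cS$
\begin{gather}
\tau_i=\ell-\ell'+O(\nu),\label{eq:taui}\\
\Gamma_a\gamma=x_a+2\lambda_a\ell(\gamma)+O(\nu^2),\qquad\Delta_{a'}\phi=y_{a'}+\nu\ell'(\phi)+O(\nu^2).\label{eq:two}
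\end{gather}

\subsection{Proof of the theorem}

Call a holomorphic function $\psi$ on $\cC\times\cS$ \emph{balanced} if it can be written as
\[\psi=s\,(e^\vartheta\ell-\ell'+t+E),\qquad s\neq0,\quad|\Re\vartheta|,|\Im\vartheta|<2\eps,\quad|t|<1/2,\quad\sup|E|<\delta.\]
This is an open condition, and it implies $|\psi|\leq3|s|$.

\begin{lemma}\label{lem:two}
If $\psi$ is balanced, there are a past letter $a$ and a future letter $a'$ such that $\psi(\Gamma_a(\cdot),\Delta_{a'}(\cdot))$ is balanced, with a new factor $s$ of modulus at most $2\nu|s|$.
\end{lemma}

\begin{proof}
By Rouch\'e's theorem, $\psi(0,y^0)=0$ for some constant $y^0$ with $|y^0-t|\leq\delta$. Choose $\iota$ so that the real and imaginary parts of $\vartheta+\eps\iota$ have modulus at most $\eps$. Then choose $a$ with this $\iota$, and $a'$, such that
\[|x_a/2-y_{a'}+y^0|\leq\nu/4.\]
For constants $(x,y)$ within $O(\nu)$ of $(0,y^0)$, Cauchy's estimates give
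\[\psi(x,y)=sA'\bigl(Ax/2-(y-y^0)+O(\nu^2)\bigr),\]
where $A=e^\vartheta(1+O(\delta))$ and $A'=1+O(\delta)$. By \eqref{eq:two},
\[\psi(\Gamma_a\gamma,\Delta_{a'}\phi)=s\nu A'\bigl(Ae^{\eps\iota}\ell(\gamma)-\ell'(\phi)+t_1+O(\nu)\bigr),\]
where $t_1=(Ax_a/2-y_{a'}+y^0)/\nu$. Since $|t_1|\leq1/4+O(\eps)$ and $\nu\ll\delta\ll\eps\ll1$, this function is balanced.
\end{proof}

By \eqref{eq:taui}, each $\tau_i$ is balanced. Iterating Lemma \ref{lem:two} at $\xi=0$ produces, for each fold, a past and a future that form a tangency. To see that it is robust, stop after $L$ steps. The function obtained remains balanced for nearby $\xi$, and we may continue from there for $l$ steps, where $l$ is the least integer with $(2\nu)^l\leq\eta$. The cost is $(2,2)$.

In the model, every unfolding function of the $i$-th fold equals $\xi_i/2$ plus a constant. The transforms are uniform contractions, so the perturbed unfolding functions are close to those of the model, uniformly over all pasts and futures. By Cauchy's estimates, our eight tangencies have independent differentials at $\xi=0$. Proposition \ref{key} gives the first assertion of the theorem.

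Local density in $\mathrm{Aut}(\C^2)$ follows, since $f\circ S_\xi\to f$ with bounded degree as $\xi\to0$. Finally, let $d$ exceed the degrees of $P$ and of the $Q_i$. Then $H_P$ is a limit of H\'enon maps of degree $d$, and composition with $S_\xi$ preserves that family.\qed

\section{Bifurcations without wandering domains}\label{sec:none}

We now prove Proposition \ref{nodensity}. Let $q$ be a monic polynomial in the bifurcation locus of polynomials of degree $d$, and let
\[f_0(z,w)=(z^d+a,q(w)),\]
with $|a|$ large. Taflin \cite{ta} proved that a product of two polynomials of degree $d$, one of which lies in the bifurcation locus, belongs to the closure of the interior of the bifurcation locus of $\cH_d(\P^2)$. So it is enough to show that no map near $f_0$ has a wandering component.

Let $K$ be the compact set of points of $\C^2$ with bounded $f_0$-orbit. The complement of $K$ is the basin of the line at infinity, on which $f_0$ acts by $u\mapsto u^d$. Hence the chain recurrent set of $f_0$ lies in the union of three disjoint invariant compact sets: $K$, the circle $\{|u|=1\}$ at infinity, and a pair of sinks.

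For large $|a|$ we have $|dz^{d-1}|>2\max(1,|q'(w)|)$ on $K$. So near $K$, a cone field around the $z$-direction is strictly invariant and uniformly expanded. The same holds near the circle for a thin cone field around the $u$-direction. These properties persist under perturbation, as do the sinks.

The chain recurrent set varies upper semicontinuously. So for $f$ close to $f_0$, every orbit eventually stays in a small neighborhood of one of the three sets. In the first two cases, the derivatives of the iterates are unbounded at some point of the orbit, which therefore lies in the Julia set. The Fatou set of $f$ is thus the union of the basins of two sinks, and all its components are preperiodic.\qed

\appendix

\section{Branches and graph transforms}\label{app}

We use the classical fact that a holomorphic self-map of a polydisk with relatively compact image has a unique fixed point, which depends holomorphically on parameters.

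Given a word $u=a_1\cdots a_n$ and $(x_0,y_n)\in X\times Y$, this fact provides a unique solution of
\[x_j=\sx_{a_j}(x_{j-1},y_j),\qquad y_{j-1}=\sy_{a_j}(x_{j-1},y_j)\qquad(1\leq j\leq n).\]
The points $(x_j,y_j)$ form an orbit segment, and they depend holomorphically on $(x_0,y_n,f)$. We set $\sx_u(x_0,y_n)=x_n$ and $\sy_u(x_0,y_n)=y_0$. Since $(x_0,y_0)$ determines its forward orbit, $\sy_u(x_0,\cdot)$ is injective.

In the same way, a curve and a hypersurface, with at least one in $\cC'$ or $\cS'$, meet in a single point that depends holomorphically on both. The transforms are defined by
\begin{align*}
\Gamma_a\gamma(y)&=\sx_a(\gamma(y_0),y),&&\text{where }y_0=\sy_a(\gamma(y_0),y),\\
\Delta_a\phi(x)&=\sy_a(x,\phi(x_1)),&&\text{where }x_1=\sx_a(x,\phi(x_1)).
\end{align*}
They are bounded and pointwise holomorphic in all variables, hence holomorphic as maps between Banach spaces. The composition rules of \S\ref{sec:def} follow from uniqueness.

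\begin{lemma}\label{lem:pert}
Suppose that $f_0$ has finitely many branches, defined near $\overline X\times\overline Y$, with values in the polydisk of radius $4/5$, and of the form
\[\sx_a(x,y)=(\lambda_ax^1,0,\dots,0)+q_a(y),\qquad\sy_a(x,y)=g_a(y).\]
Assume that $\lambda_a\neq0$, that $\|q_a'\|\leq1/100$, and that $g_a$ is univalent.

Then these branches persist for $f$ uniformly close to $f_0$ near the corresponding orbit segments. The maps $\Gamma_a$ and $\Delta_a$ vary continuously with $f$, uniformly on $\cC$ and $\cS$. The estimates (1) and (2) of Definition \ref{def:system} hold with
\[\kappa_a=2|\lambda_a|,\qquad\nu_a=2\sup|g_a'|,\qquad\Lambda_a=2/\inf|g_a'|.\]
\end{lemma}

\begin{proof}
Near $X\times g_a(\overline Y)$, the $y$-coordinate of $f_0^{n_a}$ is $g_a^{-1}(y)$. So the branches persist by the implicit function theorem, and they vary continuously in the $C^1$ topology.

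Elements of $\cC$ and $\cS$ are $10$-Lipschitz on $Y'$ and $X'$ respectively. The equations defining $y_0$ and $x_1$ are therefore uniform contractions, which gives the uniform continuity in $f$. For $f_0$, the Lipschitz constants of $\Gamma_a$ and $\Delta_a$ are at most $|\lambda_a|$ and $\frac{10}9\sup|g_a'|$. Cauchy's estimates then give (1) for nearby $f$.

For (2), let $\gamma_j=\Gamma_{a_1\cdots a_j}(x_0)$. Then $y_{j-1}=\sy_{a_j}(\gamma_{j-1}(y_{j-1}),y_j)$, so
\[\frac{dy_{j-1}}{dy_j}=\frac{\partial_y\sy_{a_j}}{1-\partial_x\sy_{a_j}\cdot\gamma_{j-1}'(y_{j-1})}.\]
Here $\|\gamma_{j-1}'(y_{j-1})\|\leq10$, and $\partial_x\sy_{a_j}$ is as small as we like. The quotient has modulus at least $1/\Lambda_{a_j}$, and we take the product over $j$.
\end{proof}

\end{document}
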